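\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{{\rm i}}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fd}{\mathfrak d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

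\title{Generic Non-Reducibility of the Nonresonant Quantum Harmonic Oscillator for Every Forcing Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a quantum harmonic oscillator in dimension $d\ge3$ with rationally independent frequencies. We show that a generic analytic potential, decaying in space and periodic or quasiperiodic in time, destroys reducibility for every nonzero forcing frequency, however small the potential is. Along a sequence of times, the Sobolev norms of generic solutions grow at least like a power of $t$.
\end{abstract}

\section{Introduction and statement}

This paper shows that reducibility can fail for all forcing frequencies at once in the Schr\"odinger equation
\begin{gather}
\label{schro}
\ii\dot\psi=\big(H_0+V(\omega t,x)\big)\psi,\qquad x\in\R^d,\quad\omega\in\R^n,\\
H_0=-\Delta+\sum_{j=1}^d\nu_j^2x_j^2,\qquad \nu_j>0 .
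\end{gather}
Here $V(\theta,x)$, $\theta\in\T^n$, is a real analytic potential tending to zero at infinity. Our only assumption on the oscillator is that $d\ge3$ and
\begin{equation}\label{NR}
\text{three of the frequencies $\nu_j$ are linearly independent over $\mathbb Q$.}
\end{equation}

The eigenvalues of $H_0$ are $\sum_j(2m_j+1)\nu_j$, $m\in\N^d$, and under \eqref{NR} their differences are dense in $\R$. Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR} obtained the first reducibility theorem in this situation. They proved that, for a small perturbation which is a polynomial of degree two in $(x,-\ii\nabla)$ and for most $\omega$, the equation is conjugate to an autonomous one and all Sobolev norms stay bounded. They left more general perturbations open. By analogy with the isotropic oscillator one would expect the same conclusion for small decaying potentials.

We prove that this expectation is false. For a generic potential, \emph{every} $\omega\neq0$ produces growth of Sobolev norms. No Diophantine condition and no excision of parameters can restore reducibility.

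The proof uses the potential to build an accelerator. At high energy a weak potential can guide a wave packet along a very long closed Lissajous curve. The two oscillation modes transversal to the curve are then driven as a Thouless pump, which absorbs one quantum $\omega$ in each cycle. This gain is a Chern number, so it persists on an interval of values of $\omega$. In dimension three there is room for enough curves to cover any compact interval of positive frequencies.

To our knowledge this is the first example in which arbitrarily small bounded perturbations of a harmonic oscillator cause growth of Sobolev norms for a set of frequencies of positive measure.

\medskip

We now recall earlier work. For bounded perturbations in dimension one, reducibility for most $\omega$ was proved in \cite{C,W,GT,HW}; the last paper also discusses Eliasson's question whether boundedness of the potential suffices. For unbounded perturbations see \cite{B}. In higher dimension, potentials were treated on $\T^d$ in \cite{EK} and for the isotropic oscillator in \cite{GP,LW}. The theorem of \cite{BGMR} was extended to coefficients of finite smoothness in \cite{J}. For nonresonant oscillators with $(\nu,\omega)$ Diophantine, \cite{BGMR2} bounds the Sobolev norms by $C_\varepsilon\av t^\varepsilon$, for all $\varepsilon>0$, when the perturbation is a subquadratic symbol in $(x,\xi)$. The only potentials in that class are polynomials.

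The known examples of polynomial growth under bounded periodic perturbations \cite{D,M1,M2} are pseudodifferential and use a frequency in exact resonance with the oscillator. Among them, Maspero's genericity theorem \cite{M2} is the closest to ours. For small quadratic perturbations growth also occurs \cite{LZZ}, but by \cite{BGMR} only for a small set of $\omega$.

Several ideas used below are borrowed. Quantized pumping is due to Thouless \cite{T}, and its use to exchange energy between two frequencies to Martin, Refael and Halperin \cite{MRH}. The approximate solutions follow the pattern of adiabatic expansions \cite{N} and Born--Oppenheimer wave packets \cite{H}. The correction in Section \ref{s:end} is Kapitza's effective potential \cite[\S30]{LL}. The proof does not rely on any theorem from these works.

\medskip

To state the result, let $\cH\!$\,%
\iffalse\fi
$\mathcal H^s$ be the domain of $H_0^{s/2}$, with norm $\|\cdot\|_s$, and write $\|\cdot\|=\|\cdot\|_0$. Fix $\sigma_0>0$ and $a\ge0$. Let $\cA$ be the Banach space of functions $V(\theta,x)$ which are real on $\T^n\times\R^d$, bounded and holomorphic for $|{\rm Im}\,\theta_i|,|{\rm Im}\,x_j|<\sigma_0$, and such that $\av{{\rm Re}\,x}^aV\to0$ uniformly as $|{\rm Re}\,x|\to\infty$. Its norm is $\sup\av{{\rm Re}\,x}^a|V|$. Multiplication by $V\in\cA$ is bounded on each $\mathcal H^s$. Hence \eqref{schro} has a unitary propagator $\cU_{V,\omega}(t,t')$, which is bounded on $\mathcal H^s$ locally uniformly in time.

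\begin{theorem}\label{main}
There is an absolute constant $\delta_*>0$ with the following property. Assume \eqref{NR}, and let $n\ge1$, $\sigma_0>0$, $0\le a\le\delta_*$. There is a dense $G_\delta$ set $\cG\subset\cA$ such that, for every $V\in\cG$ and \emph{every} $\omega\in\R^n\setminus\{0\}$:
\begin{itemize}
\item[(i)] If $0<s\le s'\le(1+\delta_*)s$, then for a residual set of data $\psi_0\in\mathcal H^{s'}$
\[
\limsup_{t\to+\infty}\ t^{-\delta_*s}\,\|\cU_{V,\omega}(t,0)\psi_0\|_s=+\infty .
\]
\item[(ii)] There are no selfadjoint operator $H_\infty$ and no norm continuous map $U$ from $\T^n$ to the unitary operators of $L^2(\R^d)$ such that
\begin{equation}\label{floquet}
\cU_{V,\omega}(t,t')=U(\omega t)\,e^{-\ii(t-t')H_\infty}\,U(\omega t')^* .
\end{equation}
\end{itemize}
\end{theorem}

In \cite{BGMR} one has \eqref{floquet} with three factors uniformly bounded on $\mathcal H^s$, for all small couplings $\epsilon$ and most $\omega$. For potentials the situation is the opposite.

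\begin{corollary}
Under the same assumptions, for a residual set of $V\in\cA$ there is a dense $G_\delta$ set of couplings $\epsilon$, containing $\mathbb Q\setminus\{0\}$, with the following property. For no $\omega\ne0$ and no $s>0$ does $\cU_{\epsilon V,\omega}$ have a decomposition \eqref{floquet} with factors uniformly bounded on $\mathcal H^s$.
\end{corollary}
\begin{proof}
Take $V\in\bigcap_{\epsilon\in\mathbb Q\setminus\{0\}}\epsilon^{-1}\cG$ and apply (i) for each $\epsilon$ with $\epsilon V\in\cG$.
\end{proof}

\begin{remark}
Some assumption on $\nu$ is necessary. If $\nu=(1,\dots,1)$, $a>0$ and $V\in\cA$, then by \cite{LW} the potential $\epsilon V$ is reducible, with bounded $\mathcal H^1$ norms, for small $\epsilon>0$ and all $\omega\in[0,2\pi)^n$ outside a set of measure $O(\epsilon^{1/6})$. Part (i) also shows that the $\av t^\varepsilon$ bound of \cite{BGMR2} does not extend to potentials.
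\end{remark}

\begin{remark}
Genericity is meant in the sense of Baire, and our $\delta_*$ is very small. The theorem does not decide whether the Floquet operator has continuous spectrum, or whether Schwartz data can grow. The case $d=2$ is not treated.
\end{remark}

\section{Proof}

We rescale the variables $x_j$ and $t$, reorder the coordinates and subtract a constant, so that
\[
H_0=\tfrac12\sum_j\nu_j(D_j^2+x_j^2-1),\qquad D_j=-\ii\partial_{x_j},
\]
where
\begin{equation}\label{normal}
\nu_1,\nu_2,\nu_3\ \text{are rationally independent},\qquad\nu_1+\nu_2+\nu_3=1,\qquad\nu_1\ge\nu_2,\nu_3 .
\end{equation}
This multiplies $V$ and $\omega$ by a constant and changes the widths of the complex strip, which play no role below. The norm $\|\psi\|_s$ is now equivalent to $\|(1+H_0)^{s/2}\psi\|$. Spectral projectors of $H_0$ are written $1(\cdots)$.

The main work is the following finite time result, proved in Section \ref{s:acc}.

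\begin{theorem}\label{acc}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $d=3$, assume \eqref{normal} and let $0<\omega_-<\omega_+$. For a sequence $r\to\infty$ there are numbers $M\ge r^{\delta_0/4}$ and real functions $W_r\in C^\infty(\T\times\R^3)$ such that:
\begin{itemize}
\item[(i)] $W_r$ is a trigonometric polynomial of degree at most $2$ in $\theta$, vanishes for $|x|>r^2$, and satisfies $|\partial_x^\alpha W_r|\le C_\alpha r^{-\delta_0(1+|\alpha|)}$ for all $\alpha$.
\item[(ii)] For every $\omega\in[\omega_-,\omega_+]$ there are $T\in(0,r^3]$ and $\psi\in C^\infty([0,T]\times\R^3)$, supported in $r^{1/2}\le|x|\le r^2$, with $\|\psi(0)\|=1$ and
\begin{gather}
\label{res}
\int_0^T\big\|(-\ii\partial_t+H_0+W_r(\omega t))\psi(t)\big\|\,dt\to0,\\
\label{ends}
\big\|1(|H_0-\tfrac12r^2|>r^{3/2})\psi(0)\big\|+\big\|1(|H_0-\tfrac12M^2r^2|>r^{3/2})\psi(T)\big\|\to0
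\end{gather}
as $r\to\infty$, uniformly in $\omega$.
\end{itemize}
\end{theorem}

The essential point is that $W_r$ does not depend on $\omega$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\delta_*=\delta_0/30$. For $j\ge2$, $1\le i\le n$ and a sign $\pm$, consider the compact set of $\omega\in[-j,j]^n$ with $\pm\omega_i\ge1/j$. Let $\cG_{i,j}^\pm$ consist of those $V$ such that, for each $\omega$ in this set, there are numbers $T,E_0,E_1$ and a unit vector $\phi=1(H_0\le E_0)\phi$ with
\begin{equation}\label{open}
E_0>j,\quad E_1\ge E_0^{1+6\delta_*},\quad0<T\le E_0^2,\quad
\big\|1(|H_0-E_1|>E_1/j)\,\cU_{V,\omega}(T,0)\phi\big\|<1/j .
\end{equation}
By Duhamel's formula, $\cU_{V,\omega}(T,0)$ is norm continuous in $(V,\omega)$. Compactness then shows that $\cG_{i,j}^\pm$ is open.

To prove density it suffices to approximate a potential $V_0$ with Gaussian decay, because $e^{-\varepsilon\sum x_l^2}V\to V$ in $\cA$ as $\varepsilon\to0$. Throughout the paper $\chi$ is a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. Apply Theorem \ref{acc} with $[\omega_-,\omega_+]=[1/j,j]$, write $x=(x',x'')\in\R^3\times\R^{d-3}$, and set
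\[
W_r'=W_r(\pm\theta_i,x')\chi(x''/r),\qquad W''_r=\chi(D_x)W_r' .
\]
Then $W_r''$ is entire and belongs to $\cA$, with norm $O(r^{2a-\delta_0})=o(1)$. Moreover $\sup|W_r''-W_r'|\le C_N\sup|\nabla_x^NW'_r|$ for all $N$, so this difference is $O(r^{-\infty})$.

Let $\Psi$ be the product of $\psi(t,x')$ and the ground state in $x''$. It is supported in $|x|\ge r^{1/2}$, where $V_0=O(r^{-\infty})$. Hence \eqref{res} holds for $\Psi$ and the potential $V=V_0+W_r''$, and Duhamel's formula gives
\[
\|\cU_{V,\omega}(T,0)\Psi(0)-\Psi(T)\|\to0 .
\]
Take $E_0=r^2$, $E_1=M^2r^2/2$, and let $\phi$ be the normalization of $1(H_0\le E_0)\Psi(0)$. By \eqref{ends}, condition \eqref{open} holds for large $r$. Thus $\cG=\bigcap\cG^\pm_{i,j}$ is a dense $G_\delta$.

Let $V\in\cG$ and $\omega\ne0$, and write $\cU=\cU_{V,\omega}$. Then \eqref{open} holds for all large $j$, so that
\[
T^{-\delta_*s}\|\cU(T,0)\|_{\mathcal H^{s'}\to\mathcal H^s}\ge c\,E_0^{-2\delta_*s}E_1^{s/2}E_0^{-s'/2}\ge c\,E_0^{\delta_*s/2}\to\infty .
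\]
The operator norm itself also tends to infinity, so $T\to\infty$. The Banach--Steinhaus theorem gives (i).

For (ii), put $t_j=\pi/E_1\to0$. Since $V$ is bounded,
\[
\cU(T+t_j,t_j)\phi=e^{-\ii t_jH_0}\,\cU(T,0)\,e^{\ii t_jH_0}\phi+O(t_j)=-\cU(T,0)\phi+o(1).
\]
But \eqref{floquet} with $U$ norm continuous would give $\|\cU(T+t_j,t_j)-\cU(T,0)\|\to0$.
\end{proof}

\section{An acceleration result}\label{s:acc}

This section contains the proof of Theorem \ref{acc}. Sobolev norms no longer appear, and $s$ now denotes a parameter along an orbit. We write $\one=(1,1,1)$.

\subsection{General strategy}

The classical orbits with equal amplitudes $\rho$ are $x_j=\rho\cos\varphi_j$, $\dot\varphi=\nu$. Replacing $\nu$ by a nearby vector $\mu$ of rational direction closes them. We call the resulting closed curves in $\T^3$ \emph{rings}. As $\rho$ varies, a ring sweeps out a two dimensional cone in $\R^3$. We place on each cone a potential which is quadratic in the distance from it, and which acts as a pump for a short interval of frequencies.

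The cones cross each other and themselves, so the potential must be switched off at the crossings. After constructing the potential (Sections \ref{s:rings}--\ref{s:cross}), we find an accelerated solution ignoring these holes (Sections \ref{s:herm}--\ref{s:packet}). We then show that it passes through them (Section \ref{s:end}).

Take $\zeta\to0$, $\mu$ and the period $Q$ from Lemma \ref{closed}, and define $r$ by $\zeta=r^{-0.39}$. Thus
\begin{equation}\label{mu}
\mu\cdot\one=1,\qquad|\mu-\nu|\lesssim r^{-1.014},\qquad r^{0.39}\lesssim Q\lesssim r^{0.78}.
\end{equation}
Lemma \ref{split}, with $h_0=r^{-\delta_0}$, gives $h\in[h_0^{1728},h_0]$ and a subgroup $\Gamma\subset\Z^3$ such that
\begin{equation}\label{gamma}
|\mu\cdot m|\le3h^{10}|m|\quad(m\in\Gamma),\qquad|\mu\cdot m|\ge h\quad(m\notin\Gamma,\ |m|\le h_0^{-1}).
\end{equation}
The other parameters are
\begin{equation}\label{param}
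g=h^8,\qquad\beta\in[gh,2gh]\cap\tfrac{2\pi}Q\Z,\qquad w=h^{-3},\qquad\Delta=rh^{-2},\qquad M=h^{-1/4}.
\end{equation}
They are the strength of the pump, its speed, the width of the potential, the energy width of the packet, and the gain in amplitude.

The constants in $\lesssim$ and $O(\cdot)$ may depend on $\nu,\omega_\pm,\delta_0$ and on orders of differentiation, but not on $r$, $\omega$, $t$ or the ring. We write $A\lessapprox B$ if $A\lesssim h^{-C}B$ with an exponent $C$ \emph{independent of $\delta_0$}, $\nu$ and $\omega_\pm$. Only finitely many such exponents are used, and we choose $\delta_0$ so small that $h^{-C}\le r^{1/100}$ for all of them. We always assume $r$ large. In particular $\beta$ exists, and
\begin{equation}\label{mismatch}
Mr|\mu-\nu|\le gh^6 .
\end{equation}

For a function $F$ of $\varphi\in\T^3$ put $\av F=\sum_{m\in\Gamma}\hat F_me^{\ii m\cdot\varphi}$. This is the average of $F$ over the translations by a closed subgroup of $\T^3$. It preserves bounds on derivatives, and $\av{\av FG}=\av F\av G$. By \eqref{normal} and \eqref{gamma}, a fixed $m\ne0$ does not belong to $\Gamma$ for large $r$. Hence $\av F-\hat F_0\to0$ uniformly, for $F$ in bounded subsets of $C^\infty$.

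\subsection{The rings}\label{s:rings}

Define
\[
\gamma(\varphi)=(\cos\varphi_j)_{j},\qquad\gamma'(\varphi)=(-\mu_j\sin\varphi_j)_j,\qquad\bn=\gamma\times\gamma' .
\]
The vector $\bn$ is normal to the cone. The next lemma finds a part of the torus where all crossings are transversal.

\begin{lemma}\label{transv}
There are an open ball $U\subset\T^3$ and $c>0$ such that, for $\mu$ near $\nu$ and $\varphi$ near $\overline U$:
\begin{itemize}
\item[(i)] $|\bn_j|,|\cos\varphi_j|,|\sin\varphi_j|\ge c$ for all $j$, and $|\cos\varphi_j|\le\frac23|\cos\varphi_1|$ for $j=2,3$;
\item[(ii)] for all $\varphi'\in\T^3$ and $\lambda\ge0$,
\[
|\gamma(\varphi')-\lambda\gamma(\varphi)|+|\bn(\varphi)\cdot\gamma'(\varphi')|\ge c\,\dist(\varphi',\{\varphi,-\varphi\}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
First take $\mu=\nu$. Let $\alpha=\nu_1^{-1}/(\nu_2^{-1}+\nu_3^{-1})\le1/2$. At the point $(\pi,\arccos\alpha,-\arccos\alpha)$ the vectors $\gamma,\gamma'$ are independent and orthogonal to $(\nu_j^{-1})_j$. So the three numbers $c_j=\bn_j\nu_j$ are equal and nonzero. Move the first angle slightly. We get a point $\varphi$ where (i) holds with strict inequalities and the $c_j$ are almost equal.

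Put $x=\gamma(\varphi)$, $A_j(u)=c_j^2(1-ux_j^2)$, and
\[
\mathcal P(u)=\sum_jA_j^2-2\sum_{i<j}A_iA_j .
\]
If $\gamma(\varphi')=\lambda x$, then Heron's identity gives
\begin{equation}\label{heron}
\mathcal P(\lambda^2)=\prod_{\pm,\pm}\big(c_1\sin\varphi_1'\pm c_2\sin\varphi_2'\pm c_3\sin\varphi'_3\big).
\end{equation}
One of the four factors is $-\bn(\varphi)\cdot\gamma'(\varphi')$. Taking $\varphi'=\varphi$ shows that $\mathcal P(u)=(u-1)\mathcal P_1(u)$ with $\mathcal P_1$ affine. We have $\mathcal P(0)<0$, since the $c_j$ are almost equal, and $\mathcal P(x_2^{-2})=(A_1-A_3)^2\ge0$. Therefore $\mathcal P_1>0$ on $[0,x_2^{-2})$. This interval contains all possible values of $\lambda^2$, since $\lambda^2\le x_1^{-2}$.

Consider the map
\[
F(\varphi',\lambda)=\big(\gamma(\varphi')-\lambda\gamma(\varphi),\ \bn(\varphi)\cdot\gamma'(\varphi')\big)\in\R^4 .
\]
At a zero of $F$ we have $\lambda=1$, hence $\varphi'_j=\pm\varphi_j$. The three numbers $c_j\sin\varphi_j$ are nonzero and have sum zero, so the three signs agree. The zeros are thus $(\pm\varphi,1)$.

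They are nondegenerate. Indeed, near them the first three equations determine $\varphi'$ as a smooth function of $\lambda$. Along this curve the last component of $F$ has a simple zero, by \eqref{heron}. Finally $(\pm\varphi,1)$ are zeros for all values of the parameters $(\varphi,\mu)$. The inverse function theorem and compactness now give (ii), uniformly for nearby parameters.
\end{proof}

For $1\le k\le\lceil\omega_+/\beta\rceil$ set $\omega_k=k\beta$ and
\[
\varphi_k(s)=\varphi_k^0+\mu s,\qquad s\in\R/Q\Z .
\]
We choose the $\varphi_k^0$ so that the following holds.
\begin{itemize}
\item[(S)] The lifts to $\R^3$ of the curves $\pm\varphi_k$ are distinct parallel lines, at distance at least $\beta\zeta$ from each other and from the zeros of $\gamma$.
\end{itemize}
To do so, project onto $\mu^\perp$. By Lemma \ref{closed}, $2\pi\Z^3$ becomes a $c\zeta$-separated lattice. Choose the $\varphi_k^0$ successively in the disc of radius $\zeta$ of $\mu^\perp$. The points $\varphi_k^0\pm\varphi_l^0$ $(l<k)$, $2\varphi^0_k$ and $\varphi_k^0+\frac\pi2(\pm1,\pm1,\pm1)$ must stay at distance $\beta\zeta$ from the lattice. This excludes an area $O(\beta^{-1}\cdot\beta^2\zeta^2)=o(\zeta^2)$, so a choice is always possible.

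Fix a nonzero $\chi_U\in C_c^\infty(U)$, $\chi_U\ge0$. Coordinates $(R,S,Y)$ near the $k$-th cone are defined by
\begin{equation}\label{chart}
x=\Phi_k(R,S,Y)=R\,\gamma(\varphi_k(S))+Y\,\frac{\bn}{|\bn|^2}(\varphi_k(S)).
\end{equation}
The Jacobian at $(1,S,0)$ is $1$. So there is $c_0>0$ such that, whenever $\varphi_k(s)\in U$, the map $\Phi_k$ is a diffeomorphism from $\{|S-s|<2c_0,\ |Y|<c_0R\}$ onto an open cone. We call this the chart at $s$, and we take $2c_0<\dist(\supp\chi_U,\T^3\setminus U)$. In a chart, $R$ and $Y$ are homogeneous of degree $1$ in $x$, and $S$ of degree $0$. On $Y=0$ one has $\nabla Y=\bn$.

\subsection{The pump}

The transversal motion takes place in $L^2(\mu^\perp)$. Let $q=(q_1,q_2,q_3)\in\mu^\perp$ be the variable, and let $p_j$ be $-\ii$ times the derivative in the direction $\mathbf e_j-\mu_j\one\in\mu^\perp$. The phase space is $Z=\{(q,p):\mu\cdot q=\one\cdot p=0\}$, of dimension four. We identify linear and quadratic forms on $Z$ with their Weyl quantizations. Put
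\[
\ell_\varphi=\sum_j\bn_j(\varphi)\,(q_j\cos\varphi_j+p_j\sin\varphi_j).
\]

Let $a_1,a_2$ be the annihilation operators for orthonormal coordinates on $\mu^\perp$, and let $|0\rangle$ be the vacuum. Fix a smooth $2\pi$-periodic function $\Theta(\sigma)$, equal to $0$ near $0$ and to $\pi/2$ near $\pi$. Define
\begin{equation}\label{v}
v(\vartheta,\sigma)=\begin{cases}(\cos\Theta,\ e^{-\ii\vartheta}\sin\Theta),&0\le\sigma<\pi,\\(\cos\Theta,\ \sin\Theta),&\pi\le\sigma<2\pi.\end{cases}
\end{equation}
The orthogonal projector $\Pi$ onto $\mathbb Cv$ is smooth on $\T^2$, although $v$ is not. With $a(v)^*=v_1a_1^*+v_2a_2^*$, set
\[
P(\vartheta,\sigma)=2(a_1^*a_1+a_2^*a_2)-a(v)^*a(v)+\tfrac32 .
\]
This is a real quadratic form, smooth on $\T^2$ and of trigonometric degree one in $\vartheta$. It is an oscillator with frequencies $1$ and $2$. Its eigenvalue $5/2$ is simple, with eigenvector $a(v)^*|0\rangle$. Locally in $(\vartheta,\sigma)$, $P$ is conjugate to a fixed oscillator by a smooth family of metaplectic operators. Hence its reduced resolvent at $5/2$ acts on the Schwartz space, smoothly in the parameters.

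\begin{lemma}\label{control}
There is a real function $\kappa(\varphi,\vartheta,\sigma)$, bounded in $C^\infty(\T^5)$ uniformly in $r$, of trigonometric degree one in $\vartheta$ and vanishing for $\varphi\notin\supp\chi_U$, such that $\av{\kappa\,\ell^2}=P$.
\end{lemma}

\begin{proof}
Each linear form on $Z$ is uniquely $\alpha\cdot q+\alpha'\cdot p$ with $\alpha\cdot\one=\alpha'\cdot\mu=0$. The expression defining $\ell_\varphi$ has this form, because $\bn\perp\gamma,\gamma'$, and $\alpha_j'/\alpha_j=\tan\varphi_j$. So $(\lambda,\varphi)\mapsto\lambda\ell_\varphi$ has locally a smooth left inverse on $(0,\infty)\times U$, and its image in $Z^*$ is open. Consequently the squares $\ell_\varphi^2$ with $\chi_U(\varphi)>0$ span all quadratic forms.

Fix a scalar product $(\cdot,\cdot)$ on quadratic forms and put $\mathcal M=\av{\chi_U\,\ell^2\otimes\ell^2}$. The full average of $\chi_U\,\ell^2\otimes\ell^2$ is positive definite, uniformly for $\mu$ near $\nu$. So the same is true of $\mathcal M(\varphi)$ for large $r$. Take $\kappa=\chi_U\,(\mathcal M^{-1}P,\ell^2)$.
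\end{proof}

The ideal potential of the $k$-th ring, in the coordinates \eqref{chart}, is
\begin{equation}\label{ideal}
V_k=g\,\kappa\big(\varphi_k(S),\,\theta-\omega_kS,\,\beta S\big)\,Y^2 .
\end{equation}
It is $Q$-periodic in $S$ and, in each chart, homogeneous of degree two in $x$.

\subsection{Crossings and definition of the potential}\label{s:cross}

Let $C_1$ be a large constant. We say that $S\in\R/Q\Z$ belongs to the bad set $B_k$ if $\varphi=\varphi_k(S)\in\supp\chi_U$ and
\begin{equation}\label{bad}
|\gamma(\varphi')-\lambda\gamma(\varphi)|\le C_1w/r
\end{equation}
for some $\lambda\ge1/(4M)$ and some point $\varphi'$ of a ring $\varphi_l$ which is not of the form $\varphi+\mu t$, $|t|\le c_0$.

\begin{lemma}\label{count}
In every interval of length $\zeta$, the $3w/r$-neighbourhood of $B_k$ has measure $\lessapprox(r\zeta)^{-1}$.
\end{lemma}

\begin{proof}
Let $I$ be an interval of length $2\zeta$ containing a point $S_*\in B_k$. Put $\varphi_*=\varphi_k(S_*)$ and $x=\gamma(\varphi_*)$. Suppose \eqref{bad} holds with $S\in I$. Then $\lambda\lesssim1$ and $|\gamma(\varphi')-\lambda x|\lesssim\zeta$. By Lemma \ref{transv}(i), $\varphi'$ lies within $O(\zeta)$ of one of the four smooth graphs
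\[
\varphi'_j=\pm\arccos\big((x_j/x_1)\cos\varphi_1'\big),\qquad j=2,3 .
\]
Cover this region by $O(1/\zeta)$ balls of radius $O(\zeta)$, equally spaced in $\varphi_1'$. Number them by increasing distance from $\{\pm\varphi_*\}$. If $\varphi'$ is in the $j$-th ball, then
\[
\dist(\varphi',\{\pm\varphi\})\gtrsim j\beta\zeta .
\]
For bounded $j$ this follows from (S), and for larger $j$ from the numbering. By (S), each ball meets $O(\beta^{-2})$ segments of rings.

Fix such a segment, $\varphi'=\varphi_l(S')$. The solutions $(S,S',\lambda)$ of \eqref{bad} under consideration lie in a cube of side $O(\zeta)$. The map
\[
F(S,S',\lambda)=\gamma(\varphi_l(S'))-\lambda\gamma(\varphi_k(S))
\]
has bounded derivatives and Jacobian $\pm\lambda\,\bn(\varphi)\cdot\gamma'(\varphi')$. Since $w/r=o(\beta\zeta)$, Lemma \ref{transv}(ii) gives $\|dF^{-1}\|\lesssim M/(j\beta\zeta)$ at each solution.

Divide the cube into $\lessapprox1$ cubes of side $c\beta\zeta/M$, with $c$ small. By Taylor's formula, two solutions in the same small cube are at distance $\lesssim Mw/(rj\beta\zeta)$. So the $j$-th ball contributes $\lessapprox1$ intervals to $B_k\cap I$, each of length $\lessapprox(rj\zeta)^{-1}$ even after enlargement by $3w/r$. Sum over $j\lesssim1/\zeta$, using $\log(1/\zeta)\lesssim h^{-1}$.
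\end{proof}

Fix an absolute $C_0$ such that the measure in Lemma \ref{count} is at most $\tau/8$, where
\begin{equation}\label{tau}
\tau=h^{-C_0}(r\zeta)^{-1}=h^{-C_0}r^{-0.61} .
\end{equation}
Note that $w/r\le\tau\le\zeta$ and $w^2r^{-2}\le\tau^3$. The next lemma provides profiles which switch the potential off on $B_k$ and make up for this nearby.

\begin{lemma}\label{profiles}
For each $k$ there are smooth real functions $b=b_0,b_1,b_2,b_3,\tilde b,\tilde b_1$ on $\R/Q\Z$ such that
\begin{gather*}
b=1\ \text{ and }\ \tilde b=0\ \text{ on }B_k,\qquad b_{j+1}'=b_j,\qquad\tilde b_1'=\tilde b-b_1^2+O(w^2r^{-2}),\\
|b_j|\lesssim\tau^j,\qquad|\tilde b|\lesssim\tau^2,\qquad|\tilde b_1|\lesssim\tau^3 .
\end{gather*}
Each differentiation costs at most a factor $r/w$ in the bounds of the second line. The functions are supported in a set $B^*$ whose $O(w/r)$-neighbourhood has measure $\lesssim Q\tau/\zeta$.
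\end{lemma}

\begin{proof}
Let $B'$ be the union of the dyadic intervals of $\R/Q\Z$, of length in $[w/r,2w/r)$, which meet the $w/r$-neighbourhood of $B_k$. As in the Calder\'on--Zygmund decomposition, let $J$ run over the maximal dyadic intervals with $|B'\cap J|>|J|/4$. These cover $B'$. By maximality and Lemma \ref{count},
\[
w/r\le|J|\le\tau,\qquad|B'\cap J|\le|J|/2,\qquad\sum|J|\le4|B'|\lesssim Q\tau/\zeta .
\]

Set $b^0=1$ on $B'$ and $b^0=0$ outside $\bigcup J$. On $J\setminus B'$ let $b^0$ be the polynomial of degree at most two for which $\int_Jb^0(s)s^i\,ds=0$, $i=0,1,2$. It is uniformly bounded, because the Gram matrix of $1,s,s^2$ is uniformly positive on subsets of $[0,1]$ of measure at least $1/2$. Thus $b^0$ has successive primitives $b_j^0=O(\tau^j)$, $j\le3$, vanishing outside $\bigcup J$.

Let $\tilde b^0$ be constant on each $J\setminus B'$ and zero elsewhere, with $\int_J\tilde b^0=\int_J(b_1^0)^2$. Then $\tilde b^0-(b_1^0)^2$ has a primitive $\tilde b_1^0=O(\tau^3)$ vanishing outside $\bigcup J$.

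Convolve all these functions with a smooth probability density $\varpi$ of scale $w/r$, supported in $[-w/r,w/r]$. Since $b^0_1$ is uniformly Lipschitz, $(b_1^0)^2*\varpi-(b_1^0*\varpi)^2=O(w^2r^{-2})$. Take $B^*=\bigcup3J$.
\end{proof}

Let $\chi_1(R)$ equal $1$ on $[3r/4,3Mr/2]$, vanish outside $[r/2,2Mr]$, and satisfy $\chi_1^{(j)}=O(r^{-j})$. Put
\begin{equation}\label{W}
\widetilde W_k=\chi_1(R)\,\chi\Big(\frac Y{2w}\Big)\Big[(1-b(S))V_k+\tilde b(S)G_k\Big],\qquad G_k=-\frac12\sum_j\nu_j(\partial_{x_j}V_k)^2 .
\end{equation}
We define $W_r(\theta,x)$ as the sum of $\widetilde W_k$ over all $k$ and all $(R,S,Y)\in\Phi_k^{-1}(x)$. This is a smooth function.

Suppose that the term at $(k,R,S,Y)$ is nonzero, so that $S\notin B_k$. Suppose also that $x$ is within $O(w)$ of $R'\gamma(\varphi_l(S'))$, with $R'\in[r/2,2Mr]$. Then \eqref{bad} holds with $\lambda=R/R'$, so $l=k$ and $|S-S'|\le c_0$. This has two consequences.

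First, at most one term of the sum is nonzero at each point. By homogeneity of the coordinates and Lemma \ref{profiles},
\[
|\partial_x^\alpha W_r|\lesssim gw^{2-|\alpha|}=h^{2+3|\alpha|},
\]
and part (i) of Theorem \ref{acc} follows.

Second, for $r-1\le\rho\le Mr$ and every $s$,
\begin{equation}\label{local}
W_r=(1-b(S))V_k+\tilde b(S)G_k\qquad\text{on the ball }|x-\rho\gamma(\varphi_k(s))|\le w .
\end{equation}
Here the right side is read in the chart at $s$, and is zero if $\varphi_k(s)\notin U$. The cutoffs in \eqref{W} equal $1$ on this ball, since $|\bn|<2$.

From now on fix $\omega\in[\omega_-,\omega_+]$ and $k$ with $|\omega-\omega_k|\le\beta$. We write $V,G$ for $V_k,G_k$ at $\theta=\omega t$, read in the chart at $s$.

\subsection{The equation in the Hermite basis}\label{s:herm}

Let $|m\rangle$, $m\in\N^3$, be the Hermite basis, so that $H_0|m\rangle=\nu\cdot m\,|m\rangle$. Introduce coordinates on $(0,\infty)^3$ by
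\[
m=E\one+\varrho q,\qquad E=\mu\cdot m=\varrho^2/2,\qquad q\in\mu^\perp .
\]
Then $dm=|\mu|^{-1}\varrho^2\,dE\,dq$ and $\nu\cdot m=E+\varrho(\nu-\mu)\cdot q$. To an amplitude $u(E,q)$ we associate the state
\[
\cF_su=\sum_me^{-\ii\varphi_k(s)\cdot m}\varrho^{-1}u(E,q)\,|m\rangle .
\]

Given $\rho\in[r-1,Mr]$, write $u=\cO(A)$ if $u$ is supported in $|E-\rho^2/2|\lesssim\Delta$, $|q|\lesssim r^{1/2}$, and
\[
|\partial_\varrho^j\partial_q^\alpha u|\lesssim A\,\Delta^{-1/2}(1+|q|)^{-N}\qquad\text{for all }j,\alpha,N .
\]
On this support $|\varrho-\rho|\lesssim h^{-2}$. Comparison of the sum with the integral gives
\begin{equation}\label{riemann}
\|\cF_su\|^2=|\mu|^{-1}\int|u|^2\,dE\,dq+O(A^2/r).
\end{equation}

Write $\varphi=\varphi_k(s)$. The ladder relations give $x_j\cF_s=\cF_s\hat x_j$, where $\hat x_j$ acts on $\tilde u=\varrho^{-1}u$ by
\[
\tilde u\mapsto2^{-1/2}\big[e^{-\ii\varphi_j}\sqrt{m_j+1}\,\tilde u(m+\mathbf e_j)+e^{\ii\varphi_j}\sqrt{m_j}\,\tilde u(m-\mathbf e_j)\big].
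\]
The $\hat x_j$ commute and are symmetric for $dE\,dq$. We have $\sqrt{2m_j}=\varrho\sqrt{1+2q_j/\varrho}$ and $\varrho D_{m_j}=\mu_jD_\varrho+p_j-\mu_j\varrho^{-1}q\cdot D_q$. So Taylor's formula yields
\begin{equation}\label{xhat}
\begin{gathered}
\hat x=\varrho\gamma+X_0+\varrho^{-1}X_1+\varrho^{-2}X_2+\text{remainder},\\
X_0=(q_j\cos\varphi_j+p_j\sin\varphi_j)_j-\gamma'D_\varrho .
\end{gathered}
\end{equation}
The $X_i$ are polynomials in $q,p,D_\varrho$ with coefficients smooth in $\varphi$. The remainder maps $\cO(A)$ to $\cO(Ar^{-3})$. The operator $D_j$ has a similar expansion, with leading term $-\varrho\sin\varphi_j$. Therefore, with $y=x-\rho\gamma(\varphi)$ and $\xi_j=D_j+\rho\sin\varphi_j$,
\begin{equation}\label{moments}
\|y^\alpha\xi^{\alpha'}\cF_su\|\lesssim A\,h^{-2|\alpha|-2|\alpha'|}\qquad\text{if }u=\cO(A).
\end{equation}

Let $V^{(4)}$ be the Taylor polynomial of degree four of $V$ at $x=\rho\gamma(\varphi)$. Put $\vartheta=\omega t-\omega_ks$ and $\sigma=\beta s$. A subscript $s$ or $E$ will denote a partial derivative in the variables $(t,s,E)$, except in $\cF_s$.

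\begin{lemma}\label{hermite}
There are symmetric operators $K_1,K_2$, polynomial in $(q,p)$ with coefficients uniformly smooth in $(\varphi,\vartheta,\sigma)$, with the following property. Set
\begin{equation}\label{K}
K(t,s,E)=g\kappa\,\ell_\varphi^2+g\varrho^{-1}K_1+g\varrho^{-2}K_2+\varrho(\nu-\mu)\cdot q .
\end{equation}
If $u=\cO(1)$ and $\partial_Eu=\cO(\Delta^{-1})$, then
\[
(H_0+V^{(4)})\cF_su=\cF_s\big[Eu+Ku+\ii K_s\,\partial_Eu+\cO(gh^2r^{-2})\big].
\]
\end{lemma}

\begin{proof}
The part of $V^{(4)}$ of degree $j$ in $y$ is proportional to $g\rho^{2-j}$. It vanishes for $j<2$ and equals $g\kappa(\bn\cdot y)^2$ for $j=2$. Put $z=\varrho-\rho$, insert \eqref{xhat} and expand $\varrho^{-1}$ in powers of $z/\rho$. Up to a remainder $\lessapprox r^{-3}$ we get
\[
g^{-1}V^{(4)}(\hat x)=A_0+\rho^{-1}A_1+\rho^{-2}A_2 ,
\]
where the $A_j$ are polynomials in $z,D_z,q,p$, independent of $\rho$. Since $\bn\perp\gamma,\gamma'$, we have $A_0=\kappa\ell_\varphi^2$.

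The dependence on $z,D_z$ is determined by two algebraic identities. To derive them, we let $\rho\to\infty$ with all other parameters and a test function of $(z,q)$ fixed. Moving the centre of the Taylor expansion by a bounded distance changes the coefficients of $V^{(4)}$, as a polynomial in $y$, by $O(\rho^{-3})$.

Replace first $(\rho,z)$ by $(\rho+\lambda,z-\lambda)$, which leaves $\hat x$ unchanged. Comparing powers of $\rho$ shows that $A_1$ and $A_2+zA_1$ do not depend on $z$.

Replace next $s$ by $s+\lambda/\rho$. This conjugates $\hat x$ by $e^{\ii\lambda E/\rho}$, since $\cF_{s+\lambda/\rho}\,e^{\ii\lambda E/\rho}=\cF_s$. As $E/\rho=\rho/2+z+z^2/(2\rho)$, the terms of order $\rho^{-1}$ give
\[
\lambda\,\partial_sA_0+A_1(D_z+\lambda)=A_1(D_z).
\]
Hence $A_1=K_1-(\partial_sA_0)D_z$, with $K_1$ a polynomial in $(q,p)$. Using $D_z=-\ii\varrho\partial_E$, we conclude that
\[
g^{-1}V^{(4)}(\hat x)=A_0+\varrho^{-1}K_1+\ii(\partial_sA_0)\partial_E+\varrho^{-2}\Big(K_2+\sum_{j\ge1}K_{2,j}D_\varrho^j\Big)
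\]
up to a remainder $\lessapprox r^{-3}$, where $K_2$ and the finitely many $K_{2,j}$ are polynomials in $(q,p)$.

The left side, $A_0$ and $\ii(\partial_sA_0)\partial_E$ are symmetric for $dE\,dq$. So is $\varrho^{-2}D_\varrho^j$, modulo $O(\varrho^{-3})$. Comparing coefficients shows that $K_1$ and $K_2$ are symmetric.

Finally $D_\varrho u=\cO(\rho/\Delta)$, so the terms $K_{2,j}$ contribute $\cO(g/(\rho\Delta))=\cO(gh^2r^{-2})$. Replacing $g\partial_sA_0$ by $K_s$ makes an error of the same size.
\end{proof}

\subsection{Homological equation and iterative lemma}

We now construct a transversal state which follows the eigenvalue $5/2$ of $P$. Put $\eta=s-t$ and regard $(\varphi,t,\eta,E)$ as independent variables, with $|\eta|\le1$ and $r^2/8\le E\le2M^2r^2$. Then
\[
\vartheta=(\omega-\omega_k)t-\omega_k\eta,\qquad\sigma=\beta(t+\eta),
\]
and $\partial_t+\partial_s$ becomes $\cD=\mu\cdot\partial_\varphi+\partial_t$.

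In this subsection $F=O(A)$ means that $F$ and all its derivatives with respect to $\partial_\varphi$, $\beta^{-1}\partial_t$, $\partial_\eta$ and $E\partial_E$ are $\lesssim A$. For functions of $q$ this is required in every Schwartz seminorm, and for polynomial operators it refers to the coefficients. By \eqref{K} and \eqref{mismatch},
\[
K=g\kappa\ell^2+K',\qquad K'=O(gh^6).
\]

Let $F=O(A)$. The first inequality in \eqref{gamma} gives $\mu\cdot\partial_\varphi\av F=O(gh^2A)$. If $\av F=0$, the second one allows us to solve the homological equation
\begin{equation}\label{homo}
-\ii\mu\cdot\partial_\varphi F^\sharp=F+O(Ar^{-\infty}),\qquad F^\sharp=\sum_{m\notin\Gamma,\ |m|\le1/h_0}\frac{\hat F_m}{\mu\cdot m}\,e^{\ii m\cdot\varphi}=O(A/h).
\end{equation}

Let $\mathsf f(\sigma)$ be the smooth periodic function equal to $(\sin^2\Theta)'$ on $[0,\pi]$ and to $0$ on $[\pi,2\pi]$. Its integral over a period is $1$.

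\begin{lemma}\label{iter}
There are a Schwartz valued function $e=O(1)$, with $\|e\|_{L^2(\mu^\perp)}=1+O(h)$, and a real function $\cE=O(g)$ such that
\begin{gather}
\label{quasi}
(-\ii\cD+K-\cE)e=O(r^{-3}),\\
\label{slopes}
E\partial_Ee=O(h^6),\qquad E\partial_E\cE=O(gh^6),\qquad(\mu\cdot\partial_\varphi+\partial_\eta)\cE=-\beta\omega\,\mathsf f(\sigma)+O(gh^2).
\end{gather}
\end{lemma}

\begin{proof}
Choose a unit vector $\tilde v(t,\eta)$ in the range of $\Pi$ by parallel transport, $d\tilde v=[d\Pi,\Pi]\tilde v$, first along $\eta=0$ and then in $\eta$ at fixed $t$. Then $e_0=a(\tilde v)^*|0\rangle=O(1)$. Scalar products being linear in the second factor, put
\[
\mathcal B=(e_0,-\ii\partial_te_0)=(\tilde v,-\ii\partial_t\tilde v).
\]
Since $(\tilde v,\partial_\eta\tilde v)=0$, the derivative $\partial_\eta\mathcal B$ is the curvature of the connection, and can be computed in any gauge. In the gauge \eqref{v}, the form $(v,-\ii\,dv)$ equals $-\sin^2\Theta\,d\vartheta$ on the first half of the cycle and $0$ on the second. Hence
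\begin{equation}\label{berry}
\partial_\eta\mathcal B=-\beta\mathsf f(\sigma)(\omega-\omega_k)-\beta\mathsf f(\sigma)\omega_k=-\beta\omega\,\mathsf f(\sigma).
\end{equation}

Start from $e=e_0-g[(\kappa\ell^2-P)e_0]^\sharp$ and $\cE=5g/2$, using Lemma \ref{control}. The residual $\mathcal R=(-\ii\cD+K-\cE)e$ equals $-\ii\partial_te_0+O(gh^2)$.

Suppose that, for some $j\ge1$,
\[
\mathcal R=O(gh^j),\qquad e=e_0+O(h),\qquad\cE=\av\cE=\tfrac52g+O(gh).
\]
Using the reduced resolvent, define
\begin{align*}
\cE'&=(e_0,\av{\mathcal R})=O(gh^j),\\
e'&=-g^{-1}(P-\tfrac52)^{-1}\big(\av{\mathcal R}-\cE'e_0\big)=O(h^j),\\
e''&=-\big[\mathcal R-\av{\mathcal R}+g(\kappa\ell^2-P)e'\big]^\sharp=O(gh^{j-1}).
\end{align*}
The last bracket has zero average, because $e'=\av{e'}$. Replace $(e,\cE)$ by $(e+e'+e'',\cE+\cE')$. By \eqref{homo}, up to $O(r^{-\infty})$ the new residual is
\[
(-\ii\cD+K'+\tfrac52g-\cE)e'+(-\ii\partial_t+K-\cE)e''-\cE'(e+e'+e''-e_0)=O(gh^{j+1}).
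\]
After a number of steps bounded in terms of $\delta_0$ we reach \eqref{quasi}.

The first correction is $\cE'=\mathcal B+O(gh^2)$, so $\cE=\frac52g+\mathcal B+O(gh^2)$. With \eqref{berry} this gives the last formula in \eqref{slopes}. The variable $E$ enters only through $K'$, and we may omit $K'$ until the residual is $O(gh^6)$. Doing so gives the first two formulas.

It remains to make $\cE$ real. Put $\mathcal N=\av{\|e\|^2}^{1/2}=1+O(h)$. Since $K$ is symmetric and $\cE=\av\cE$, equation \eqref{quasi} gives $\cD\mathcal N=-({\rm Im}\,\cE)\mathcal N+O(r^{-3})$. The pair $(e/\mathcal N,{\rm Re}\,\cE)$ therefore has all the required properties.
\end{proof}

\subsection{The accelerated wave packet}\label{s:packet}

Substitute $\varphi=\varphi_k(s)$ and $\eta=s-t$. Then $e,\cE$ are functions of $(t,s,E)$, and $\cD=\partial_t+\partial_s$. The centre of the packet is defined by
\begin{equation}\label{ode}
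\dot s=1+\cE_E(t,s,\bar E),\qquad\dot{\bar E}=-\cE_s(t,s,\bar E),\qquad s(0)=0,\quad\bar E(0)=r^2/2 .
\end{equation}
By \eqref{slopes}, as long as the solution stays in the domain of Lemma \ref{iter},
\[
s(t)-t=O(gh^6r^{-2}t),\qquad\bar E(t)=\frac{r^2}2+\frac{\beta\omega}{2\pi}\,t+O(1+h\beta t).
\]
So $\bar E$ reaches $M^2r^2/2$ at a first time
\begin{equation}\label{T}
T\lesssim M^2r^2/(gh).
\end{equation}
Indeed, until then $|s-t|\lesssim M^2h^5=o(1)$ and $\rho(t):=(2\bar E(t))^{1/2}\in[r-1,Mr]$, so the solution does not leave the domain.

Let $f(t,E)=\Delta^{-1/2}\chi((E-\bar E(t))/\Delta)$, and write $f'=\partial_Ef$. Let $\Omega(t)$ be a primitive of $\bar E\cE_E-\cE$ along \eqref{ode}. Define
\[
\phi(t)=e^{\ii\Omega(t)}\cF_{s(t)}\big[\chi(q/r^{1/2})\,u\big],\qquad u=f\,e+\ii f'e_s ,
\]
where $e,e_s$ are evaluated at $(t,s(t),E)$. By \eqref{riemann}, $\|\phi(t)\|$ is bounded above and below. Moreover
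\begin{equation}\label{spec}
1(|H_0-\bar E(t)|>r^{3/2})\,\phi(t)=0 .
\end{equation}

From now on $y,\xi,V,G$ refer to the moving centre $(\rho(t),s(t))$. On the ball $|y|\le w$ put
\[
L=-\ii\partial_t+H_0+V .
\]
Let $\fA$ be the algebra of differential operators $\sum_\alpha a_\alpha(t,y)\xi^\alpha$ of bounded order such that each derivative of each $a_\alpha$ is $\lessapprox1$ on this ball. It contains $V$ and $G$. For $X=\rho\gamma(\varphi)$ and $\Xi_j=-\rho\sin\varphi_j$, the quantities
\begin{equation}\label{centre}
\dot X_j-\nu_j\Xi_j,\qquad\dot\Xi_j+\nu_jX_j
\end{equation}
are bounded with all their time derivatives, by \eqref{mismatch}, \eqref{slopes} and \eqref{ode}. It follows that $[L,\fA]\subset\fA$.

\begin{proposition}\label{packet}
The function $\phi^\flat=\chi(4y/w)\phi$ satisfies $\|\phi^\flat-\phi\|=O(r^{-\infty})$ and $\|L\phi^\flat\|\lesssim gh^2r^{-2}$. For $A\in\fA$ one has $\|A\phi^\flat\|\lessapprox1$ and $\|AL\phi^\flat\|\lessapprox r^{-2}$.
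\end{proposition}

\begin{proof}
We compute the amplitude of $e^{-\ii\Omega}(-\ii\partial_t+H_0+V^{(4)})\phi$ modulo $\cO(gh^2r^{-2})$, using Lemma \ref{hermite}. The cutoff in $q$ produces errors $\cO(r^{-\infty})$ and is omitted from the notation. The terms containing $f''$ are multiplied by $K_s$ or $\dot{\bar E}$, so they are $\cO(g\Delta^{-2})$. The terms in which $\dot s-1$ multiplies a derivative of $e$, or $K_s$ multiplies an $E$-derivative of $e$, are $\cO(gh^6r^{-2})$. What remains is
\[
\big(\dot\Omega+(1-\dot s)E\big)u+\ii\dot{\bar E}f'e+f(-\ii\cD+K)e+\ii f'\big[(-\ii\cD+K)e_s+K_se\big].
\]
By \eqref{quasi} and its derivative in $s$, this equals
\[
\big(\dot\Omega+(1-\dot s)E+\cE\big)u+\ii\big(\dot{\bar E}+\cE_s\big)f'e+\cO(r^{-3}).
\]
By \eqref{ode} and the choice of $\Omega$, the first coefficient vanishes to second order at $E=\bar E$, and the second coefficient vanishes there. By \eqref{slopes}, the two terms are $\cO(\Delta^2gh^6r^{-4})=\cO(gh^2r^{-2})$ and $\cO(gh^6r^{-2})$. So the whole amplitude is $\cO(gh^2r^{-2})$.

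On the ball, $V-V^{(4)}\in r^{-3}\fA$. Since $h^{-2}/w=h$, estimate \eqref{moments} shows that $\phi$ and all $\xi^\alpha\phi$ are $O(r^{-\infty})$ in $L^2(|y|\ge w/4)$. This controls $\phi^\flat-\phi$ and the commutator of $L$ with the cutoff. All the estimates now follow from \eqref{moments}.
\end{proof}

\subsection{Passing through the holes and proof of Theorem \ref{acc}}\label{s:end}

By \eqref{local}, on the ball the true operator $-\ii\partial_t+H_0+W_r(\omega t)$ equals
\[
L'=L-b(S)V+\tilde b(S)G .
\]
Below, $fA$ stands for $f(S(x))A$, with $f$ a function of one variable and $A\in\fA$. In every such term $A$ will contain a factor $V$ or a derivative of $V$. So the term vanishes near the times when $\varphi_k(s(t))\notin U$, at which $S$ is undefined. A finite sum of terms $fA$ is called \emph{small} if $|f|\lesssim\tau$ in each term. It is called \emph{negligible} if $|f|\lesssim\tau^3$ and $\supp f\subset B^*$ in each term.

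\begin{proposition}\label{holes}
There is a small operator $\mathcal T$ such that $L'(1+\mathcal T)-(1+\mathcal T)L$ is negligible.
\end{proposition}

\begin{proof}
Put $\fd X=L'X-XL$. Write $X\equiv X'$ if $X-X'$ is the sum of a negligible operator and $\fd$ of a small one. We must show that $\fd1=-bV+\tilde bG\equiv0$.

At $y=0$ one has $\nabla S\cdot\rho\gamma'=1$. By homogeneity and \eqref{mu}, it follows that $\sum_j\nu_j(\partial_jS)D_j\in1+r^{-1}\fA$. Hence
\[
[L,f(S)]=-\ii f'+r^{-1}f'A'+r^{-2}f''A''
\]
with $A',A''\in\fA$ independent of $f$, and
\begin{equation}\label{d}
\fd(fA)=-\ii f'A+f[L,A]-bfVA+\tilde bfGA+(r^{-1}f'A'+r^{-2}f''A'')A .
\end{equation}

Suppose that $f$ is supported in $B^*$ and $|f^{(j)}|\lesssim r^j\tau^3$ for $j\le2$. Then \eqref{d} gives $f'A\equiv0$. By Lemma \ref{profiles} and \eqref{tau}, this applies to
\[
f=b_3,\quad b_1b_2,\quad b_1^3,\quad\tilde b_1,\quad r^{-1}b_2,\quad r^{-1}b_1^2,\quad r^{-2}b,\quad r^{-2}(b_1^2)' .
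\]
Consequently $FA\equiv0$ whenever $F$ is one of
\begin{equation}\label{list}
b_2,\quad bb_2+b_1^2,\quad bb_1^2,\quad\tilde b-b_1^2,\quad r^{-1}b_1,\quad r^{-1}bb_1,\quad r^{-2}b',\quad r^{-2}(b_1^2)'' .
\end{equation}
Using \eqref{d} with $f=r^{-1}b_1$, we may add $r^{-1}b$ to this list. Three more applications of \eqref{d} give
\begin{align*}
\fd(\ii b_1V)&\equiv bV+\ii b_1[L,V]-\ii bb_1V^2,\\
\fd(b_2[L,V])&\equiv-\ii b_1[L,V]+b_1^2V[L,V],\\
\fd(-\tfrac12b_1^2V^2)&\equiv\ii bb_1V^2-\tfrac12b_1^2[L,V^2].
\end{align*}
The left sides are $\equiv0$. Adding the three lines to $\fd1$, we get
\[
\fd1\equiv\tilde bG+\tfrac12b_1^2\,[V,[L,V]].
\]
Now $[V,[L,V]]=\sum_j\nu_j(\partial_jV)^2=-2G$. So $\fd1\equiv(\tilde b-b_1^2)G\equiv0$, by \eqref{list}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acc}]
Part (i) was proved in Section \ref{s:cross}. Also $M=h^{-1/4}\ge r^{\delta_0/4}$, and $T\le r^3$ by \eqref{T}. Set $\psi=(1+\mathcal T)\phi^\flat$. Then $\|\psi-\phi\|\lessapprox\tau$, so \eqref{spec} gives \eqref{ends}. By (S), $|\gamma(\varphi_k(s))|\gtrsim\beta\zeta$. Since $r\zeta=r^{0.61}$, the function $\psi$ is supported in $r^{1/2}\le|x|\le r^2$.

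On the ball, $S=s(t)+O(w/r)$. So a negligible operator vanishes unless $s(t)$ is within $O(w/r)$ of $B^*$. Since $\dot s=1+o(1)$, Lemma \ref{profiles} shows that these times form a subset of $[0,T]$ of measure $\lesssim(T+Q)\tau/\zeta$. Propositions \ref{packet} and \ref{holes} give
\[
\int_0^T\|L'\psi\|\,dt\lesssim Tgh^2r^{-2}+h^{-C}\Big(T\tau r^{-2}+(T+Q)\frac{\tau^4}\zeta\Big).
\]
By \eqref{T}, the first term is $\lesssim M^2h=h^{1/2}$. By \eqref{tau}, the rest is
\[
\lessapprox r^{-0.61}+r^{-2}\zeta^{-5}=r^{-0.61}+r^{-0.05}.
\]
Both tend to zero, which proves \eqref{res}. Finally divide $\psi$ by $\|\psi(0)\|$, which is bounded below.
\end{proof}

\appendix
\section{Two arithmetic lemmas}

These lemmas are the reason why no Diophantine condition on $\nu$ is needed. The first uses independent triples of best approximations, in the manner of \cite{DS}. What matters in Section \ref{s:end} is that its exponent $13/5$ exceeds $5/2$.

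\begin{lemma}\label{closed}
Assume \eqref{normal}. For a sequence $\zeta\to0$ there are vectors $\mu$ with $\mu\cdot\one=1$ and $|\mu-\nu|\le C\zeta^{13/5}$ such that:
\begin{itemize}
\item[(i)] the flow $\varphi\mapsto\varphi+\mu s$ on $\T^3$ has minimal period $Q\in[c\zeta^{-1},C\zeta^{-2}]$;
\item[(ii)] distinct lines of $\R\mu+2\pi\Z^3$ are at distance at least $c\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha=(\nu_2/\nu_1,\nu_3/\nu_1)$. Let $q_1<q_2<\cdots$ be the positive integers at which $\dist(q\alpha,\Z^2)$ attains a new minimum $\varepsilon_k=|q_k\alpha-p_k|$, and put $v_k=(q_k,p_k)\in\Z^3$. Since $\varepsilon_k$ decreases, consecutive $v_k$ are not parallel. Hence
\[
1\le|q_kp_{k-1}-q_{k-1}p_k|\le2q_k\varepsilon_{k-1}.
\]
For $0<j\le q_k/2$ we have $\dist(jp_k/q_k,\Z^2)\ge\varepsilon_{k-1}-\varepsilon_k/2\ge\varepsilon_{k-1}/2$. By symmetry this holds for $0<j<q_k$. Thus $v_k$ is primitive, the lattice $\Z^2+\Z p_k/q_k$ is $\varepsilon_{k-1}/2$-separated, and $q_k\le C\varepsilon_{k-1}^{-2}$. So for every large $k$ the pair $\mu=v_k/(v_k\cdot\one)$, $\zeta=\varepsilon_{k-1}$ satisfies (i), (ii) and $|\mu-\nu|\le C\varepsilon_k/q_k$.

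For infinitely many $k$ the vectors $v_{k-1},v_k,v_{k+1}$ are independent. Otherwise all $v_k$ with $k$ large would lie in one rational plane, and so would $\nu$. For such $k$,
\[
1\le|\det(v_{k-1},v_k,v_{k+1})|\le3q_{k+1}\varepsilon_k\varepsilon_{k-1}.
\]
If $\varepsilon_k\le\varepsilon_{k-1}^{8/5}$, use $v_k$, since $\varepsilon_k/q_k\le2\varepsilon_k\varepsilon_{k-1}\le2\varepsilon_{k-1}^{13/5}$. Otherwise use $v_{k+1}$, since $\varepsilon_{k+1}/q_{k+1}\le3\varepsilon_k^2\varepsilon_{k-1}\le3\varepsilon_k^{21/8}$ and $21/8>13/5$.
\end{proof}

The second lemma is an elementary case of the separation into slow and equidistributed motions used in \cite{GrT}.

\begin{lemma}\label{split}
For $\mu\in\R^3$ and $0<h_0<1$ there are $h\in[h_0^{1728},h_0]$ and a subgroup $\Gamma\subset\Z^3$ satisfying \eqref{gamma}.
\end{lemma}

\begin{proof}
Let $h_j=h_0^{12^j}$. Let $F_j$ be the real span of the $m\in\Z^3$ with $|m|\le h_0^{-1}$ and $|\mu\cdot m|<h_j$. These spaces decrease, so $F_j=F_{j+1}$ for some $j\le3$. Take $h=h_j$ and $\Gamma=F_j\cap\Z^3$. The second inequality in \eqref{gamma} holds by definition. The space $F_j$ has a basis of integer vectors $m_i$ with $|m_i|\le h^{-1}$ and $|\mu\cdot m_i|<h^{12}$. By Cramer's rule, the coordinates of $m\in\Gamma$ in this basis are at most $h^{-2}|m|$ in modulus. This gives the first inequality.
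\end{proof}

\end{document}
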